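\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Theorem*}{Theorem}

\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\sph}{\mathbb S}
\newcommand{\mm}{\mathbb M}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Embedded constant mean curvature hypersurfaces with round boundary that are not spherical caps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:}
We prove that the spherical cap conjecture for embedded hypersurfaces is false in every dimension $n\geq3$. Whenever $n=p+q$ with $p,q\geq1$, a round $(n-1)$-sphere of $\rr^{n+1}$ bounds compact embedded hypersurfaces of constant mean curvature homeomorphic to $\sph^p\times\sph^q$ minus a ball. Such hypersurfaces also exist in $\hh^{n+1}$, in $\sph^{n+1}$ and in $\hh^n\times\rr$.}

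\section{Introduction}

By a theorem of A.~D. Alexandrov \cite{A}, the round spheres are the only closed embedded hypersurfaces of $\rr^{n+1}$ with constant mean curvature. The embedded \emph{spherical cap conjecture} is the corresponding statement with boundary: a compact connected embedded hypersurface of $\rr^{n+1}$ with constant mean curvature $H\neq0$, bounded by a round $(n-1)$-sphere $\Gamma$, should be a piece of a round sphere.

We begin with the results closest to this question. Let $P$ be the hyperplane containing $\Gamma$. If the hypersurface lies on one side of $P$, the conjecture follows from Alexandrov reflection. M. Koiso \cite{Ko} proved it when the hypersurface does not meet $P$ outside the ball bounded by $\Gamma$. F. Brito, R. Sa Earp, W. Meeks and H. Rosenberg \cite{BMRS} proved it under a transversality assumption along $\Gamma$. L. Al\'ias and J. Malacarne \cite{AM} showed that no extra assumption is needed if the mean curvature is replaced by a higher order mean curvature $H_r$, $r\geq2$; see \cite{ALM} for the other space forms. Their method leaves out $r=1$.

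For immersed surfaces in $\rr^3$, N. Kapouleas \cite{Ka} found examples of every genus at least three bounded by a circle; they have self-intersections. Immersed disks bounded by a circle are caps, by recent theorems of J.~M. Espinar \cite{E} and of D. Maximo and I. Nunes \cite{MN}.

This paper deals with the dimensions $n\geq3$, and disproves the conjecture in all of them (see Theorem \ref{main}). By a \emph{round} $(n-1)$-sphere we mean a geodesic sphere of a totally geodesic hypersurface.

\begin{Theorem*}
Let $n=p+q\geq3$ with $p,q\geq1$. Let $\mm$ be $\rr^{n+1}$, $\hh^{n+1}$ or $\sph^{n+1}$, and let $H>0$, $H>1$ or $H\geq0$, respectively. Then $\mm$ contains infinitely many non congruent compact smooth embedded hypersurfaces that have constant mean curvature $H$, are bounded by a round $(n-1)$-sphere, and are homeomorphic to $\sph^p\times\sph^q$ minus an open ball.
\end{Theorem*}

The condition $H>1$ in $\hh^{n+1}$ cannot be relaxed: for $|H|\leq1$, B. Nelli and H. Rosenberg \cite{NR} proved that an embedded hypersurface with round boundary is umbilical. For $p,q\geq2$ our examples are simply connected, in contrast with \cite{E,MN}. We do not prescribe the radius $r$ of the boundary together with $H$. It comes out of the construction, and in $\rr^{n+1}$ it satisfies $0.94<Hr<1$.

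A related work is that of B. Nelli and G. Pipoli \cite{NP}, who extended to $\hh^n\times\rr$ a theorem of A. Ros and H. Rosenberg \cite{RR}. They determine the topology of a hypersurface with small boundary in a halfspace by cutting it into pieces that are graphs in different coordinates. The graph property comes from reflections, in particular in vertical hyperplanes, and from barriers. The hypersurface we build is also a union of graphs. The pieces are radial graphs over a large spherical cap and over two copies of the complementary small cap. They meet along a product of spheres $T\subset\Gamma$, where we insert half of Enneper's surface in the directions normal to $T$.

Two difficulties arise. The two graphs over the small cap must not cross. Moreover, the size of $\Gamma$ and the position of $T$ must satisfy two balancing equations, and for $p\neq q$, which is unavoidable when $n$ is odd, no symmetry locates $T$. We deal with them by means of:
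\begin{itemize}
\item an infinitesimal Alexandrov reflection in vertical hyperplanes, with a singular barrier along $T$ (Lemma \ref{reflection}). It orders the sheets and also makes the linearized problem uniquely solvable. As $\Gamma$ is round, the hyperplanes can be taken through its axis, so the Lima\c con estimate of \cite{NP} is not needed;
\item an inequality of Rellich--Pohozaev type on $\Gamma$ (Lemma \ref{rellich}). Together with the monotonicity given by the reflection, it determines the sign of the imbalance when $T$ is close to collapsing.
\end{itemize}

Several tools are borrowed. The Jacobi field of a rotation preserving the boundary was used in \cite{ALP}. The half Enneper surface was studied by B. White \cite{W} and J. P\'erez \cite{P}. Solving the equation modulo a finite dimensional space, which is then removed by a degree argument, is the method of \cite{Ka}. Our weighted estimates follow a standard pattern, for which see \cite{MP}. Non rotational immersed minimal surfaces near multiply covered catenoids were found in \cite{HR}.

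Section \ref{sec-branched} introduces the branched sphere and studies its Jacobi fields. Section \ref{sec-model} describes the model hypersurfaces and perturbs them. Section \ref{sec-main} contains the proof of the Theorem and its consequence in $\hh^n\times\rr$. The main symbols are listed in the Appendix.

\section{The branched sphere}\label{sec-branched}

Let $S\subset\mm$ be a geodesic sphere of mean curvature $H$, and rescale $\mm$ so that $S$ is isometric to the unit sphere of $\rr^p\times\rr^q\times\rr$. We identify a neighborhood of $S$ with $S\times(-h_0,h_0)$, where the second coordinate $h$ is the signed distance to $S$, positive outside. By the Gauss equation, the Jacobi operator of $S$ is
$$J=\Delta+n$$
in all three ambient spaces. The group $G=O(p)\times O(q)$ acts on $\mm$ by isometries, and \emph{invariant} will mean $G$-invariant. Away from the poles we write the points of $S$ as
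$$(x',x'',z)=(\sech y\,\cos\theta\;\omega',\ \sech y\,\sin\theta\;\omega'',\ \tanh y),$$
with $y\in\rr$, $\theta\in[0,\frac\pi2]$, $\omega'\in\sph^{p-1}$, $\omega''\in\sph^{q-1}$. Then
\begin{equation}\label{J}
J=\cosh^2y\,\big(\partial_y^2-(n-2)\tanh y\,\partial_y+\Delta_{\sph^{n-1}}\big)+n.
\end{equation}
We have $Jz=0$. A solution of $Ju=0$ that depends only on $y$ and is bounded near a pole is a multiple of $z$.

Fix $d\in(0,\frac13]$ and $\tau\in(0,\frac\pi2)$. The round sphere $\Gamma=S\cap\{y=d\}$ is the union of
$$A=\Gamma\cap\{\theta<\tau\},\qquad T=\Gamma\cap\{\theta=\tau\},\qquad B=\Gamma\cap\{\theta>\tau\}.$$

\begin{Definition}{\em
Let $C_0$ be the cap $\{y\leq d\}$ of $S$, and let $C_A,C_B$ be two copies of the cap $\{y\geq d\}$. The \emph{branched sphere} $\Sigma$ with parameters $(d,\tau)$ is obtained by gluing $C_A$ to $C_0$ along $\overline A$, and $C_B$ to $C_0$ along $\overline B$. We denote by $\Pi:\Sigma\to S$ the natural projection.}
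\end{Definition}

The boundary of $\Sigma$ consists of the copy of $\overline B$ in $C_A$ and the copy of $\overline A$ in $C_B$. Hence $\Pi$ maps it bijectively onto $\Gamma$. On $\Sigma\setminus T$ we use the metric, the coordinates and the operator $J$ pulled back by $\Pi$. Near $T$ set
$$w=\sech d\,\big((\theta-\tau)+i(y-d)\big).$$
Going around $T$ through $C_A$, $C_0$ and $C_B$, the argument of $w$ increases from $0$ to $3\pi$. So we can write
$$w=\zeta^3/3,\qquad \im\zeta\geq0,$$
and the coordinates $(\zeta,\omega',\omega'')$ make $\Sigma$ a smooth compact manifold with boundary. The glued sets $A$ and $B$ correspond to $\arg\zeta=\frac\pi3$ and $\arg\zeta=\frac{2\pi}3$.

\begin{Remark}\label{topology}{\em
Identify each cap with $D^p\times D^q$ so that $\overline A=\partial D^p\times D^q$ and $\overline B=D^p\times\partial D^q$. If $D^k_\pm$ are the hemispheres of $\sph^k$, this identifies $\Sigma$ with
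$$(D^p_-\times D^q_-)\cup(D^p_+\times D^q_-)\cup(D^p_-\times D^q_+).$$
Thus $\Sigma$ is homeomorphic to $\sph^p\times\sph^q$ minus an open ball.}
\end{Remark}

\subsection{Reflection in vertical hyperplanes}

Fix a smooth function $\chi(y)\geq0$, not identically zero, with support in $[2,3]$. Let $\chi_A$ be equal to $\chi$ on $C_A$ and to zero on the rest of $\Sigma$, and define $\chi_B$ likewise.

\begin{Definition}{\em
An invariant function $v\in C^0(\Sigma)\cap C^\infty(\Sigma\setminus T)$ is \emph{admissible with coefficient} $c\in\rr$ if, for some constants $a_A,a_B$,
$$Jv=a_A\chi_A+a_B\chi_B\ \text{ on }\Sigma\setminus T,\qquad v=0\ \text{ on }\partial\Sigma,$$
and near $T$
\begin{equation}\label{expansion}
|v-c\im\zeta^2|+|\zeta|\,|\nabla_\zeta(v-c\im\zeta^2)|\leq C|\zeta|^{5/2}.
\end{equation}}
\end{Definition}

Let $\sigma_s$ be the reflection in the vertical hyperplane $x_1'\cos s+x_1''\sin s=0$. It preserves $\Gamma$, and $\sigma_0\in G$. For an invariant function $v$ on a cap,
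$$\frac{d}{ds}\Big|_{s=0}(v-v\circ\sigma_s)=2Kv,\qquad K=x_1'\partial_{x_1''}-x_1''\partial_{x_1'},\qquad Kv=\omega_1'\omega_1''\,v_\theta .$$
So the first order form of Alexandrov's comparison is a maximum principle for $Kv$.

\begin{Lemma}\label{reflection}
Let $v$ be admissible with coefficient $c$.
\begin{enumerate}
\item If $c=0$, then $v=0$ and $a_A=a_B=0$.
\item If $c>0$, then $v|_{C_0}$ is positive on $A$ and negative on $B$.
\item If $c>0$ and $a_A=a_B=0$, then $v|_{C_A}>v|_{C_B}$ on $\{y\geq d\}\setminus T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first show that $c\geq0$ implies $v_\theta\leq0$. Let $Q=S\cap\{x_1'\geq0,\ x_1''\geq0\}$ and $\Sigma^+=\Pi^{-1}(Q)\setminus T$. The Killing field $K$ is tangent to the level sets of $y$. Hence $J(Kv)=0$, and $Kv$ vanishes on $\partial\Sigma\setminus T$. It also vanishes over $\partial Q$. Since
$$\partial_{\re w}\im\zeta^2=2\im(1/\zeta)\leq0,$$
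estimate \eqref{expansion} gives $Kv\leq C|\zeta|^{-1/2}$ on $\Sigma^+$ near $T$.

We now construct a barrier. The first Dirichlet eigenfunction of $Q$ is $x_1'x_1''$, with eigenvalue $2(n+1)>n$. Therefore the first eigenfunction $\Phi_0$ of a slightly larger domain satisfies $\Phi_0>0$ and $J\Phi_0<0$ on $Q$. Near $T$ put
$$\Phi_1=|\zeta|^{-2/3}\cos\big(\tfrac34(\arg\zeta-\tfrac\pi2)\big)\geq\cos\tfrac{3\pi}8\,|\zeta|^{-2/3}.$$
Then $\Delta_w\Phi_1=(\frac49-\frac9{16})|\zeta|^{-6}\Phi_1$. On invariant functions the principal part of $J$ is a positive multiple of $\Delta_w$, and the other terms of $J\Phi_1$ are $O(|\zeta|^{-3}\Phi_1)$. So $J\Phi_1<0$ near $T$. Cutting $\Phi_1$ off and adding a large multiple of $\Phi_0\circ\Pi$, we get a function $\Phi>0$ with $J\Phi<0$ on $\Sigma^+$ and $\Phi\geq\Phi_1$ near $T$.

The quotient $Kv/\Phi$ vanishes on the boundary of $\Sigma^+$ and has nonpositive upper limit at $T$. If its supremum $\mu$ were positive, $Kv-\mu\Phi$ would have an interior maximum equal to zero. This is impossible because $J(Kv-\mu\Phi)>0$. Hence $v_\theta\leq0$.

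1. Applying this to $v$ and $-v$, we see that on each cap $v$ depends only on $y$. It vanishes for $y=d$, because it vanishes on $T$. On $C_0$ it is a multiple of $z$, and $z(d)\neq0$, so $v=0$ there. As $v$ is smooth across $A$, both $v|_{C_A}$ and its normal derivative vanish for $y=d$. Green's formula gives $a_A\int_{C_A}\chi z=\int_{C_A}zJv=0$. Thus $a_A=0$, and then $v=0$ on $C_A$. The same holds on $C_B$.

2. The restriction of $v$ to $\partial C_0$ is nonincreasing in $\theta$. By \eqref{expansion} it has the stated signs near $T$.

3. The difference $v|_{C_A}-v|_{C_B}$ solves $Ju=0$ on the cap $\{y>d\}$, and its boundary values are positive outside $T$ by item 2. Since $z>0$ on the closed cap, the strong maximum principle applies to $u/z$.
\end{proof}

By item 1 there is at most one admissible function with coefficient $1$. Its existence will be proved in Lemma \ref{solution}. We next look for parameters for which $a_A=a_B=0$.

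\subsection{Two operators on $\Gamma$}

Identify $\Gamma$ with $\sph^{n-1}$, with its measure normalized to have mass one. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm, and $\bar f$ for the mean of $f$. The invariant functions have an orthonormal basis $e_0=1,e_2,e_4,\dots$, where $e_l$ is a spherical harmonic of degree $l$, with eigenvalue $\mu_l=l(l+n-2)$. It is a Jacobi polynomial of degree $l/2$ in $\cos2\theta$, which we take with positive leading coefficient. By the three term recurrence \cite[\S4.5]{Sz}, multiplication by $\cos^2\theta$ is tridiagonal in this basis, and as $l\to\infty$
\begin{equation}\label{recurrence}
\alpha_l:=\langle\cos^2\theta\,e_l,e_{l+2}\rangle\to\tfrac14,\qquad \beta_l:=\langle\cos^2\theta\,e_l,e_l\rangle\to\tfrac12 .
\end{equation}

For $l\geq2$, let $u_l(y)e_l$ be a nonzero solution of $Ju=0$ that is smooth at the south pole, and let $\lambda_l=u_l'/u_l$. By \eqref{J},
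$$\lambda_l'=\mu_l-n\sech^2y+(n-2)\lambda_l\tanh y-\lambda_l^2,\qquad\lambda_l(-\infty)=l .$$
The right-hand side is at least $2l-3>0$ when $\lambda_l=l-1$, and it is negative when $\lambda_l=l+n-1$. So $\lambda_l$ stays between these values, and $u_l$ never vanishes. The difference $\delta_l=\lambda_l-l-\frac{n-2}2(1+\tanh y)$ is then uniformly bounded and satisfies $\delta_l'=-2l\delta_l+O(1)$. Hence, uniformly in $y\in\rr$,
\begin{equation}\label{symbol}
l-1\leq\lambda_l\leq l+n-1,\qquad \lambda_l=l+\tfrac{n-2}2(1+\tanh y)+O(1/l).
\end{equation}
Define operators on invariant functions by
$$L_\pm e_0=0,\qquad L_-e_l=\lambda_l(d)e_l,\qquad L_+e_l=\lambda_l(-d)e_l\qquad(l\geq2).$$
If $\bar f=0$, then $L_-f$ is the derivative $\partial_y$ along $\Gamma$ of the solution of $Ju=0$ on $\{y\leq d\}$ with boundary value $f$. Similarly $L_+f$ is the derivative $-\partial_y$ of the solution on $\{y\geq d\}$. These operators make sense also for $d=0$, and their eigenvalues are continuous in $d$. By \eqref{symbol}, $\langle L_\pm f,f\rangle\geq\|f-\bar f\|^2$, and $\langle L_\pm f,f\rangle$ is comparable to $\|f-\bar f\|^2_{H^{1/2}}$ uniformly in $d$.

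Consider on $\Gamma$ the smooth vector field $Z=\sin\theta\cos\theta\,\partial_\theta=-\frac12\nabla\cos^2\theta$. Since $\Delta\cos^2\theta=2p-2n\cos^2\theta$, we have $\dv Z=q-n\sin^2\theta$.

\begin{Lemma}\label{rellich}
For every $\delta>0$ there is $C_\delta$, independent of $d$, such that every invariant $f\in H^1(\Gamma)$ satisfies
$$\langle L_\pm f,Zf\rangle\geq-\Big(\frac{q-1}2+\delta\Big)\langle L_\pm f,f\rangle-C_\delta\|f-\bar f\|^2 .$$
\end{Lemma}

\begin{proof}
By density we may assume that $f=\sum f_le_l$ is a finite sum. The product rule for $\Delta(\cos^2\theta\,e_l)$ gives
$$\langle Ze_l,e_k\rangle=\tfrac14(\mu_k-\mu_l-2n)\langle\cos^2\theta\,e_l,e_k\rangle+\tfrac p2\langle e_l,e_k\rangle .$$
Write $\lambda_l$ for the eigenvalues of $L_\pm$. As $\mu_{l+2}-\mu_l=4l+2n$, we get
$$\langle L_\pm f,Zf\rangle=\sum_{l\geq2}\frac{p-n\beta_l}2\,\lambda_lf_l^2+\sum_{l\geq2}\alpha_l\big(l\lambda_{l+2}-(l+n)\lambda_l\big)f_lf_{l+2}.$$
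By \eqref{recurrence} and \eqref{symbol}, the coefficients in the two sums are $(\frac{p-q}4+o(1))\,l$ and $-(\frac{n-2}4+o(1))\,l$, uniformly in $d$. Now use $2|f_lf_{l+2}|\leq f_l^2+f_{l+2}^2$ and $\frac{p-q}4-\frac{n-2}4=-\frac{q-1}2$. The finitely many terms for which the errors are too large are absorbed in $C_\delta\|f-\bar f\|^2$.
\end{proof}

\subsection{Balancing}

Let $v$ be admissible with positive coefficient. Let $g$, $f_A$, $f_B$ be the boundary values on $\Gamma$ of its restrictions to $C_0$, $C_A$, $C_B$. Then $f_A=0$ on $B$, $f_B=0$ on $A$, and $g=f_A+f_B$. By Lemma \ref{reflection},
$$f_A\geq0\geq f_B,\qquad m_A:=\overline{f_A}>0>m_B:=\overline{f_B}.$$
Therefore $a_A=a_B=0$ if and only if both
$$P_1=a_Am_A+a_Bm_B\qquad\text{and}\qquad P_2=a_Am_A-a_Bm_B$$
vanish.

\begin{Lemma}\label{signs}
There are $\tau_0\in(0,\frac\pi4)$ and $d_0\in(0,\frac13)$, depending only on $p$ and $q$, with the following properties.
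\begin{enumerate}
\item $P_1<0$ if $d=\frac13$.
\item For every $d\in(0,\frac13]$, $P_2>0$ if $\tau=\tau_0$, and $P_2<0$ if $\tau=\frac\pi2-\tau_0$.
\item $P_1>0$ if $d=d_0$ and $\tau_0\leq\tau\leq\frac\pi2-\tau_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{expansion}, $|\nabla v|\leq C|w|^{-1/3}$ near $T$. Thus $g,f_A,f_B\in H^1(\Gamma)$, and on each cap $v_y(y,\cdot)$ converges in $L^2(\Gamma)$ as $y\to d$. Set
$$\kappa=\frac{z'(d)}{z(d)}=\frac2{\sinh 2d}.$$
Expanding in the basis $e_l$, we find at $y=d$
\begin{align*}
\partial_y(v|_{C_0})&=L_-g+\kappa(m_A+m_B),\\
\partial_y(v|_{C_A})&=-L_+f_A+\kappa m_A-\gamma a_A,
\end{align*}
and the analogous formula on $C_B$. The constant term in the second line comes from Green's formula for $v$ and $z$ on $C_A$, and $\gamma=\gamma(d)$ is a positive multiple of $\int_{C_A}\chi z>0$. Since $v$ is smooth across $A$ and $B$,
\begin{equation}\label{matching}
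\begin{aligned}
L_-g+L_+f_A&=b_A:=-\kappa m_B-\gamma a_A&&\text{on }A,\\
L_-g+L_+f_B&=b_B:=-\kappa m_A-\gamma a_B&&\text{on }B.
\end{aligned}
\end{equation}
Multiplying by $f_A$ and $f_B$ respectively, and integrating, we get
$$b_Am_A+b_Bm_B=E:=\langle L_-g,g\rangle+\langle L_+f_A,f_A\rangle+\langle L_+f_B,f_B\rangle>0 .$$
The signs of $P_1,P_2$ do not change when $v$ is multiplied by a positive number, so we assume $E=1$. Then $g-\bar g$, $f_A-m_A$ and $f_B-m_B$ are bounded in $H^{1/2}$ independently of $(d,\tau)$, and
\begin{equation}\label{P}
\gamma P_1=2\kappa\,m_A|m_B|-1,\qquad \gamma P_2=1-2b_Am_A .
\end{equation}

1. Since $f_Af_B=0$, we have $\langle f_A-m_A,f_B-m_B\rangle=m_A|m_B|$. Hence
$$1\geq\|g-\bar g\|^2+\|f_A-m_A\|^2+\|f_B-m_B\|^2\geq6\,m_A|m_B|.$$
For $d=\frac13$ we have $\kappa<3$, and \eqref{P} gives $P_1<0$.

2. Consider a sequence of such functions with $\tau\to0$. We may assume that $d$ converges in $[0,\frac13]$. As $f_A$ vanishes on at least half of $\Gamma$, the mean $m_A$ is bounded. So $f_A$ is bounded in $H^{1/2}$, hence precompact in $L^2$. The measure of its support tends to zero, and therefore $f_A\to0$ in $L^2$ and weakly in $H^{1/2}$.

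Let $\mathcal D$ be the space of smooth invariant functions that vanish near $\{\theta=0\}$. A closed submanifold of positive codimension has zero $H^{1/2}$-capacity, so $\mathcal D$ is dense among the invariant functions of $H^{1/2}$. A fixed $\psi\in\mathcal D$ is eventually supported in $B$, and then
\begin{equation}\label{test}
b_B\bar\psi=\langle L_-g+L_+f_B,\psi\rangle=\langle L_-g+L_+f_B,\psi-1\rangle .
\end{equation}
The last term is at most $C\|\psi-1\|_{H^{1/2}}$ in absolute value. Taking $\psi$ close to $1$ we deduce $b_B\to0$. By \eqref{test} again, any weak limit $f$ of $f_B-m_B$ satisfies $\langle(L_-+L_+)f,\psi\rangle=0$ for all $\psi\in\mathcal D$. Since $\bar f=0$, this gives $f=0$. Thus $g-\bar g$, $f_A-m_A$ and $f_B-m_B$ all tend to zero in $L^2$.

Now multiply the equations \eqref{matching} by $Zf_A$ and $Zf_B$, integrate and add. By Lemma \ref{rellich},
\begin{align*}
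-b_A\langle f_A,\dv Z\rangle-b_B\langle f_B,\dv Z\rangle
&=\langle L_-g,Zg\rangle+\langle L_+f_A,Zf_A\rangle+\langle L_+f_B,Zf_B\rangle\\
&\geq-\frac{q-1}2-o(1).
\end{align*}
The term $b_B\langle f_B,\dv Z\rangle=b_B\langle f_B-m_B,\dv Z\rangle$ tends to zero. Since $f_A\geq0$ is supported in $\{\theta\leq\tau\}$, we have $\langle f_A,\dv Z\rangle=(q+o(1))m_A$. Therefore
$$\limsup b_Am_A\leq\frac{q-1}{2q}<\frac12 .$$
By \eqref{P}, $P_2>0$ for all small $\tau$, uniformly in $d$. Exchanging $p$ with $q$, $\theta$ with $\frac\pi2-\theta$, $A$ with $B$ and $v$ with $-v$ preserves the coefficient and changes the sign of $P_2$. This gives the second inequality, and fixes $\tau_0$.

3. Otherwise there is a sequence with $d\to0$, $\tau\to\tau_\infty\in[\tau_0,\frac\pi2-\tau_0]$ and $P_1\leq0$. Then $\kappa\to\infty$, and $m_Am_B\to0$ by \eqref{P}. By the symmetry just used, we may assume $m_A\to0$.

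The measures of $A$ and $B$ are bounded below, so $f_A$ and $f_B$ are bounded in $H^{1/2}$. Testing \eqref{matching} with fixed functions shows that $b_A$ and $b_B$ are bounded. Since $f_A\geq0$, it tends weakly to zero. Since $b_Am_A+b_Bm_B=1$, a subsequence of $f_B$ tends weakly to some $f$ with $\bar f\neq0$. On $\{\theta<\tau_\infty\}$ the function $f$ vanishes and, by \eqref{matching}, $L_-f$ is constant, where now $d=0$.

Let $u=\sum_{l\geq2}\langle f,e_l\rangle\frac{u_l(y)}{u_l(0)}e_l$. It is an $H^1$ solution of $Ju=0$ on the lower hemisphere, and its Dirichlet and Neumann data are both constant on $\{\theta<\tau_\infty\}$. So $u$ is smooth up to that open part of the boundary, and $Ku$ has zero Cauchy data there. By unique continuation $Ku=0$. Thus $f$ is constant, hence zero, which contradicts $\bar f\neq0$.
\end{proof}

From now on $(d,\tau)$ belongs to the rectangle
$$\mathcal R=[d_0,\tfrac13]\times[\tau_0,\tfrac\pi2-\tau_0],$$
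and all constants are uniform on $\mathcal R$. Fix $r_0>0$ so small that $\zeta$ is a coordinate on $U=\{|\zeta|<3r_0\}$ and that $\chi_A=\chi_B=0$ there. We identify the manifolds $\Sigma$ by equivariant diffeomorphisms that depend smoothly on $(d,\tau)$ and preserve $\zeta$ on $U$.

\section{Model hypersurfaces}\label{sec-model}

The map $\Pi$ has constant mean curvature and round boundary, but it is not an immersion along $T$. In this section we remove the branching.

\subsection{Half of Enneper's surface}

For $\varepsilon>0$ and $\im\zeta\geq0$ let
$$\mathcal E_\varepsilon(\zeta)=\big(\tfrac13\zeta^3+\varepsilon^2\bar\zeta,\ \varepsilon\im\zeta^2\big)\in\mathbb C\times\rr,\qquad \rho=(|\zeta|^2+\varepsilon^2)^{1/2}.$$
This map is harmonic and conformal, with induced metric $\rho^4|d\zeta|^2$. It is therefore a minimal immersion, bounded by the real axis, and $\mathcal E_\varepsilon(\varepsilon\zeta)=\varepsilon^3\mathcal E_1(\zeta)$. Denote by $(w,h)$ the coordinates of $\mathbb C\times\rr$. The unit normal $N$ and the second fundamental form $\mathrm{II}$ satisfy
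\begin{equation}\label{enneper}
\langle N,\partial_h\rangle=\frac{|\zeta|^2-\varepsilon^2}{\rho^2},\qquad|N-\partial_h|=\frac{2\varepsilon}\rho,\qquad|\mathrm{II}|=\frac{\sqrt8\,\varepsilon}{\rho^4}.
\end{equation}

\begin{Lemma}\label{half}
\begin{enumerate}
\item For every $\delta\geq0$, the map $F_\delta(\zeta)=(\frac13\zeta^3+\delta^2\bar\zeta,\im\zeta^2)$ is injective on $\{\im\zeta\geq0\}$. It is an immersion at $\zeta$ unless $\zeta=0$ and $\delta=0$.
\item Let $u$ be a Jacobi field of $\mathcal E_1$ that vanishes on the boundary. If $|u|\leq C(1+|\zeta|)^{5/2}$ and $\int_0^\pi u(3e^{it})\sin jt\,dt=0$ for $j=1,2$, then $u=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1. Write $\zeta=\zeta_1+i\zeta_2$ and fix the value $2k=2\zeta_1\zeta_2$ of the last component. If $k\neq0$, then $\zeta_1$ has the sign of $k$, and $\re w=\frac13\zeta_1^3+\delta^2\zeta_1-k^2/\zeta_1$ is strictly increasing in $\zeta_1$. If $k=0$, then either $\zeta_2=0$ and $w=\frac13\zeta_1^3+\delta^2\zeta_1$, or $\zeta_1=0$ and $w=-i(\frac13\zeta_2^3+\delta^2\zeta_2)$. In all cases $w$ determines $\zeta$. For $\delta>0$ the map $F_\delta$ differs from $\mathcal E_\delta$ by a linear isomorphism. For $\delta=0$ its first component is a local diffeomorphism at every $\zeta\neq0$.

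2. The Jacobi equation is $\Delta_\zeta u+8(1+|\zeta|^2)^{-2}u=0$. The coefficient of $\sin jt$ in $u(re^{it})$ is bounded at $r=0$, so it is a multiple of
$$r^j\,\frac{(j+1)+(j-1)r^2}{1+r^2}.$$
The growth bound excludes $j\geq3$, and the integral conditions exclude $j=1,2$.
\end{proof}

\subsection{Approximate solutions}

Near $T$, an invariant hypersurface is determined by its profile in the coordinates $(w,h)$. Let $\eta=\eta(|\zeta|)$ be a cutoff function, equal to $1$ for $|\zeta|\leq r_0$ and to $0$ for $|\zeta|\geq2r_0$. Define an equivariant map $X_\varepsilon:\Sigma\to\mm$ by $X_\varepsilon=\Pi$ outside $U$, and on $U$ by
$$w=\tfrac13\zeta^3+\varepsilon^2\eta\,\bar\zeta,\qquad h=\varepsilon\eta\im\zeta^2,$$
leaving $\omega',\omega''$ unchanged. For small $\varepsilon$ it is an immersion. On the real axis $h=0$, and $w$ is real with positive derivative. So $X_\varepsilon$ maps $\partial\Sigma$ diffeomorphically onto $\Gamma$.

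By \eqref{enneper} there is a smooth vector field $V$ along $\mathcal E_1$ such that $\nu:=\langle V,N\rangle>0$ everywhere and $V=\partial_h$ for $|\zeta|\geq2$. Put $V_\varepsilon=V(\zeta/\varepsilon)$ on $U$, and $V_\varepsilon=\partial_h$ elsewhere. For a small function $\varphi$ on $\Sigma$ let
$$X_{\varepsilon,\varphi}=X_\varepsilon+\varphi V_\varepsilon,$$
where the sum is taken in the coordinates $(w,h)$ on $U$, and in the coordinate $h$ elsewhere. Let $H(\varphi)$ be its mean curvature, with the orientation that gives $S$ mean curvature $H$. We separate the constant, linear and higher order terms:
$$n\big(H-H(\varphi)\big)=\mathcal Z_\varepsilon+\mathcal L_\varepsilon\varphi+\mathcal Q_\varepsilon(\varphi).$$
Here $\mathcal L_\varepsilon$ is an equivariant second order elliptic operator on $\Sigma$.

We use weighted norms on invariant functions. For $|\zeta_0|\leq r_0$ and $\rho_0=\rho(\zeta_0)$, take the $C^{k,1/2}$ norm of $\hat\zeta\mapsto\rho_0^{-s}\varphi(\rho_0\hat\zeta)$ on
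$$\{|\hat\zeta-\zeta_0/\rho_0|\leq\tfrac14,\ \im\hat\zeta\geq0\}.$$
Let $\|\varphi\|_{k,s}$ be the supremum of these norms plus the $C^{k,1/2}$ norm of $\varphi$ outside $\{|\zeta|<r_0/2\}$. Let $\mathcal Y$ be the space of invariant $C^{0,1/2}$ functions with the norm $\|\cdot\|_{0,-7/2}$. Let $\mathcal X$ be the space of invariant $C^{2,1/2}$ functions that vanish on $\partial\Sigma$ and satisfy
\begin{equation}\label{gauge}
\int_0^\pi\varphi(3\varepsilon e^{it})\sin jt\,dt=0,\qquad j=1,2,
\end{equation}
with the norm $\|\cdot\|_{2,5/2}$.

\begin{Lemma}\label{estimates}
There is a constant $C$ such that the following hold for all small $\varepsilon$.
\begin{enumerate}
\item $\|\mathcal Z_\varepsilon\|_{\mathcal Y}\leq C\varepsilon$.
\item If $\|\varphi_1\|_{\mathcal X},\|\varphi_2\|_{\mathcal X}\leq t\leq\varepsilon^{1/2}/C$, then $X_{\varepsilon,\varphi_i}$ are immersions and
$$\|\mathcal Q_\varepsilon(\varphi_1)-\mathcal Q_\varepsilon(\varphi_2)\|_{\mathcal Y}\leq C\varepsilon^{-1/2}\,t\,\|\varphi_1-\varphi_2\|_{\mathcal X}.$$
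\item The map $(\varphi,a_A,a_B)\mapsto\mathcal L_\varepsilon\varphi-a_A\chi_A-a_B\chi_B$ is an isomorphism from $\mathcal X\times\rr^2$ onto $\mathcal Y$, and its inverse has norm at most $C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On compact subsets of $\Sigma\setminus T$, the map $X_\varepsilon$ is a smooth deformation of $\Pi$ with normal velocity $\eta\im\zeta^2$. Hence, smoothly on such sets,
\begin{equation}\label{outer}
\mathcal L_\varepsilon\to J,\qquad\varepsilon^{-1}\mathcal Z_\varepsilon\to J(\eta\im\zeta^2)\qquad\text{as }\varepsilon\to0.
\end{equation}
So in items 1 and 2 we only need to consider $|\zeta|\leq r_0$.

1. Let $x=(w,h)$, and let $N$ and $\mathrm{II}$ be the Euclidean normal and second fundamental form of a profile surface. Then $n$ times the mean curvature of the associated hypersurface has the form $\mathcal A(x,N)[\mathrm{II}]+\mathcal B(x,N)$, with $\mathcal A,\mathcal B$ smooth and $\mathcal A$ linear in $\mathrm{II}$. The metric of the orbit space is $|dw|^2+dh^2$ at $x=0$, so $\mathcal A(0,N)$ is the trace. The plane $h=0$ is the profile of $S$, so $\mathcal B((w,0),\partial_h)=nH$. As $\mathcal E_\varepsilon$ is minimal, \eqref{enneper} gives
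$$|\mathcal Z_\varepsilon|\leq C\big(|x|\,|\mathrm{II}|+|h|+|N-\partial_h|\big)\leq C\varepsilon/\rho.$$
The same bound holds for $\rho|\nabla_\zeta\mathcal Z_\varepsilon|$, and item 1 follows.

2. On each set used in the definition of the norms, dilate the coordinates $(w,h)$ by $\rho_0^{-3}$. Then $\mathcal E_\varepsilon$ becomes $\mathcal E_{\varepsilon/\rho_0}(\hat\zeta)$, with $|\hat\zeta|^2+(\varepsilon/\rho_0)^2$ bounded above and away from zero. The rescaled immersions are thus uniformly nondegenerate, and $V_\varepsilon$ is uniformly transverse to them. The immersions, the fields $V_\varepsilon$ and the rescaled coefficients $\mathcal A,\mathcal B$ are bounded in every $C^k$. So $\rho_0^3H(\varphi)$ is a uniformly smooth, uniformly elliptic operator applied to $\rho_0^{-3}\varphi$. The $C^{2,1/2}$ norm of $\rho_0^{-3}\varphi$ is at most $\rho_0^{-1/2}\|\varphi\|_{\mathcal X}$. By Taylor's formula, the $C^{0,1/2}$ norm of $\rho_0^3(\mathcal Q_\varepsilon(\varphi_1)-\mathcal Q_\varepsilon(\varphi_2))$ is at most $C\rho_0^{-1}t\|\varphi_1-\varphi_2\|_{\mathcal X}$. Multiply by $\rho_0^{1/2}$ and use $\rho_0\geq\varepsilon$.

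3. The Dirichlet problem for $\mathcal L_\varepsilon$ on invariant functions has index zero, because $\mathcal L_\varepsilon-\mu$ is equivariant and invertible for large $\mu$. We have imposed two conditions and added two unknowns, so the index is still zero. It therefore suffices to prove a uniform a priori estimate.

Set $\rho=1$ outside $U$. By the Schauder estimates on the rescaled sets, it is enough to bound $\sup\rho^{-5/2}|\varphi|+|a_A|+|a_B|$. Suppose that this quantity equals $1$ along a sequence with $\varepsilon\to0$, while the images tend to zero in $\mathcal Y$. Then $\|\varphi\|_{\mathcal X}$ is bounded, and we may assume that $(d,\tau)$ converges. By \eqref{outer}, a subsequence converges on compact subsets of $\Sigma\setminus T$ to an admissible function with coefficient $0$. By Lemma \ref{reflection} the limit is zero and $a_A,a_B\to0$. Hence there are points $\zeta_0\to0$ where $\rho^{-5/2}|\varphi|\geq\frac12$. After passing to a subsequence, one of two cases occurs.

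If $|\zeta_0|/\varepsilon\to\infty$, the functions $|\zeta_0|^{-5/2}\varphi(|\zeta_0|\zeta)$ subconverge to a nonzero harmonic function on the half plane. It vanishes on the boundary and is bounded by $|\zeta|^{5/2}$. Its Fourier sine coefficients are combinations of $r^j$ and $r^{-j}$ bounded by $Cr^{5/2}$ on $(0,\infty)$. So they all vanish, a contradiction.

If $|\zeta_0|/\varepsilon$ is bounded, the functions $\varepsilon^{-5/2}\varphi(\varepsilon\zeta)$ subconverge to some $\hat\varphi\neq0$ such that $\nu\hat\varphi$ is a Jacobi field of $\mathcal E_1$. Indeed, the tangential part of $\hat\varphi V$ does not change the mean curvature of a minimal surface to first order. Since $\nu$ is bounded, and constant on $|\zeta|=3$, condition \eqref{gauge} and Lemma \ref{half} give $\hat\varphi=0$, again a contradiction.
\end{proof}

\begin{Lemma}\label{solution}
For all small $\varepsilon$ and all $(d,\tau)\in\mathcal R$ there is $(\varphi^\varepsilon,a_A^\varepsilon,a_B^\varepsilon)\in\mathcal X\times\rr^2$, of norm at most $C\varepsilon$ and continuous in $(d,\tau)$, such that
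\begin{equation}\label{equation}
n\big(H-H(\varphi^\varepsilon)\big)=a_A^\varepsilon\chi_A+a_B^\varepsilon\chi_B .
\end{equation}
For every $(d,\tau)\in\mathcal R$ there is exactly one admissible function $v$ with coefficient $1$. Its constants $a_A,a_B,m_A,m_B$ are continuous on $\mathcal R$. As $\varepsilon\to0$,
$$\varepsilon^{-1}(a_A^\varepsilon,a_B^\varepsilon)\to(a_A,a_B),\qquad\eta\im\zeta^2+\varepsilon^{-1}\varphi^\varepsilon\to v\ \text{ in }C^0(\Sigma),$$
uniformly on $\mathcal R$.
\end{Lemma}

\begin{proof}
Write \eqref{equation} as $\mathcal L_\varepsilon\varphi-a_A\chi_A-a_B\chi_B=-\mathcal Z_\varepsilon-\mathcal Q_\varepsilon(\varphi)$ and invert the left-hand side. By Lemma \ref{estimates} we get a contraction of a ball of radius $C\varepsilon$, with Lipschitz constant $O(\varepsilon^{1/2})$. It depends continuously on $(d,\tau)$, and so does its fixed point.

Take any sequence $(\varepsilon_j,d_j,\tau_j)\to(0,d,\tau)$. The solutions divided by $\varepsilon_j$ are bounded in $\mathcal X\times\rr^2$. So a subsequence converges in $C^2$ on compact subsets of $\Sigma\setminus T$ and, because of the weight, uniformly on $\Sigma$. By \eqref{outer} and item 2 of Lemma \ref{estimates}, the limit of $\eta\im\zeta^2+\varepsilon_j^{-1}\varphi^{\varepsilon_j}$ is admissible with coefficient $1$. By Lemma \ref{reflection} it depends only on $(d,\tau)$. This gives both the uniform convergence and the continuity of the limit.
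\end{proof}

\section{Main Theorem}\label{sec-main}

We can now prove the result of the Introduction in a more precise form.

\begin{Theorem}\label{main}
Let $n=p+q\geq3$ with $p,q\geq1$, and let $S\subset\mm$ be a geodesic sphere with mean curvature $H$. For every small $\varepsilon>0$ there is a compact smooth embedded $G$-invariant hypersurface $M_\varepsilon\subset\mm$ with constant mean curvature $H$, homeomorphic to $\sph^p\times\sph^q$ minus an open ball. Its boundary is a round sphere $S\cap\{y=d_\varepsilon\}$, with $d_0\leq d_\varepsilon\leq\frac13$. As $\varepsilon\to0$, $M_\varepsilon$ tends to $S$ in the Hausdorff distance, and the maximum of the norm of its second fundamental form tends to infinity.
\end{Theorem}

The last property implies that infinitely many of the $M_\varepsilon$ are non congruent. In $\rr^{n+1}$ the boundary radius satisfies $Hr=\sech d_\varepsilon$, and $\sech\frac13>0.94$.

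\begin{proof}
We first choose the parameters, and then show that the resulting immersion is injective.

\medskip
{\bf Claim A.} For every small $\varepsilon$ there is $(d_\varepsilon,\tau_\varepsilon)\in\mathcal R$ at which $a_A^\varepsilon=a_B^\varepsilon=0$.

\smallskip
By Lemma \ref{solution}, the continuous functions
\begin{equation}\label{miranda}
\varepsilon^{-1}(a_A^\varepsilon m_A+a_B^\varepsilon m_B),\qquad\varepsilon^{-1}(a_A^\varepsilon m_A-a_B^\varepsilon m_B)
\end{equation}
converge uniformly on $\mathcal R$ to $P_1$ and $P_2$. By Lemma \ref{signs}, for small $\varepsilon$ the first has opposite signs on the sides $d=d_0$ and $d=\frac13$. The second has opposite signs on the other two sides. By the Poincar\'e--Miranda theorem they have a common zero. Since $m_A,m_B\neq0$, the Claim follows.

\medskip
At any such zero, $Y_\varepsilon=X_{\varepsilon,\varphi^\varepsilon}$ is an immersion with constant mean curvature $H$. It is smooth up to the boundary by elliptic regularity. Since $\varphi^\varepsilon=0$ on $\partial\Sigma$, it maps $\partial\Sigma$ diffeomorphically onto $\Gamma$.

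Suppose that, for some sequence $\varepsilon\to0$ and some choice of zeros, there are points $\xi_\varepsilon\neq\xi_\varepsilon'$ of $\Sigma$ with $Y_\varepsilon(\xi_\varepsilon)=Y_\varepsilon(\xi_\varepsilon')$. We may assume that $(d_\varepsilon,\tau_\varepsilon)\to(d,\tau)$, $\xi_\varepsilon\to\xi$ and $\xi'_\varepsilon\to\xi'$. Then $\Pi(\xi)=\Pi(\xi')$, so either both limit points lie in $T$ or neither does. By Lemma \ref{solution}, the admissible function $v$ with coefficient $1$ for $(d,\tau)$ has $a_A=a_B=0$.

\medskip
{\bf Claim B.} The points $\xi,\xi'$ cannot lie outside $T$.

\smallskip
Away from $T$, the maps $Y_\varepsilon$ converge in $C^1$ to the immersion $\Pi$. So they are injective on a fixed neighborhood of $\xi$, and $\xi\neq\xi'$. Hence $\xi$ and $\xi'$ are the two copies, in $C_A$ and $C_B$, of a point of $\{y\geq d\}\setminus T$. Near them
$$\varepsilon^{-1}h\circ Y_\varepsilon=\eta\im\zeta^2+\varepsilon^{-1}\varphi^\varepsilon\to v .$$
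Thus $v(\xi)=v(\xi')$, which contradicts item 3 of Lemma \ref{reflection}.

\medskip
{\bf Claim C.} The points $\xi,\xi'$ cannot lie in $T$.

\smallskip
Suppose they do. As $Y_\varepsilon$ does not change $\omega',\omega''$, the points $\xi_\varepsilon,\xi'_\varepsilon$ have distinct coordinates $\zeta_\varepsilon,\zeta_\varepsilon'$. Let $s=\max\{|\zeta_\varepsilon|,|\zeta_\varepsilon'|,\varepsilon\}$, so that $s\to0$. We may assume $\varepsilon/s\to\delta\in[0,1]$. If $(w,h)$ are the components of $Y_\varepsilon$, consider on the closed unit half disk the maps
$$\zeta\longmapsto\Big(\frac{w(s\zeta)}{s^3},\ \frac{h(s\zeta)}{\varepsilon s^2}\Big).$$
We have $|\varphi^\varepsilon V_\varepsilon|+\rho|\nabla_\zeta(\varphi^\varepsilon V_\varepsilon)|\leq C\varepsilon\rho^{5/2}$. So these maps differ from $F_{\varepsilon/s}$ by $O(s^{1/2})$ in $C^1$, and they converge in $C^1$ to $F_\delta$. By Lemma \ref{half}, $F_\delta$ is injective. Hence, along a subsequence, $\zeta_\varepsilon/s$ and $\zeta'_\varepsilon/s$ have the same limit $\zeta_*$. Since $\max\{|\zeta_*|,\delta\}=1$, the map $F_\delta$ is an immersion at $\zeta_*$. The rescaled maps are then injective on a fixed neighborhood of $\zeta_*$, a contradiction.

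\medskip
Claims B and C show that $Y_\varepsilon$ is an embedding for all small $\varepsilon$, whichever zero is chosen in Claim A. Let $M_\varepsilon=Y_\varepsilon(\Sigma)$. Its topology is given by Remark \ref{topology}. It tends to $S$ because the distance between $Y_\varepsilon$ and $\Pi$ tends uniformly to zero. Finally, the profiles $\varepsilon^{-3}(w,h)(\varepsilon\zeta)$ converge to $\mathcal E_1$ in $C^2$ on compact sets. So the second fundamental form of $M_\varepsilon$ along $T$ is of order $\varepsilon^{-3}$.
\end{proof}

It is observed in \cite[Section 4]{NP} that a compact embedded hypersurface of $\hh^n\times\rr$ with constant mean curvature, bounded by a geodesic sphere of a slice and lying on one side of that slice, is rotational. The halfspace assumption there is necessary.

\begin{Corollary}
Let $n=p+q\geq3$ with $p,q\geq1$. For every sufficiently large $H$, some geodesic sphere of a slice of $\hh^n\times\rr$ bounds a compact embedded hypersurface with constant mean curvature $H$, homeomorphic to $\sph^p\times\sph^q$ minus an open ball.
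\end{Corollary}

\begin{proof}
Multiply the metric of $\hh^n\times\rr$ by $H^2$, and use normal coordinates on each factor. As $H\to\infty$ these metrics converge smoothly on compact sets to the Euclidean one. They are $O(n)$-invariant, and the $O(n)$-orbits off the axis are geodesic spheres of slices.

Carry out the construction above for the unit sphere of $\rr^{n+1}$, and fix a small $\varepsilon$. By Lemma \ref{estimates}, the linearization of \eqref{equation} at its solution is invertible for every $(d,\tau)\in\mathcal R$. By the implicit function theorem and the compactness of $\mathcal R$, equation \eqref{equation}, with prescribed mean curvature $1$, can be solved for the rescaled metric when $H$ is large. The solutions are continuous in $(d,\tau)$ and converge uniformly to the Euclidean ones. The functions \eqref{miranda} keep their strict signs on the sides of $\mathcal R$, so they still have a common zero. As $H\to\infty$ these zeros accumulate only at Euclidean zeros, where the immersion is an embedding. Embeddings of a compact manifold form an open set in $C^1$, and the result follows by scaling back.
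\end{proof}

\section*{Appendix: list of notations}

\begin{itemize}
\item[1)] Sets and maps:
\begin{itemize}
\item[$S$, $\Gamma$:] the geodesic sphere of mean curvature $H$ and its parallel $\{y=d\}$;
\item[$A,T,B$:] the parts of $\Gamma$ where $\theta<\tau$, $\theta=\tau$, $\theta>\tau$;
\item[$\Sigma$, $\Pi$:] the branched sphere $C_0\cup C_A\cup C_B$ and its projection to $S$;
\item[$\mathcal E_\varepsilon$:] half of Enneper's surface, of size $\varepsilon^3$;
\item[$X_\varepsilon$, $Y_\varepsilon$:] the approximate and the exact solution.
\end{itemize}
\item[2)] Operators:
\begin{itemize}
\item[$J$:] the Jacobi operator of $S$, see \eqref{J};
\item[$K$:] the rotation field obtained from the reflections $\sigma_s$;
\item[$L_\pm$:] the Dirichlet-to-Neumann operators of the two caps, with the constant mode removed;
\item[$\mathcal L_\varepsilon$:] the linearized mean curvature operator of $X_\varepsilon$.
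\end{itemize}
\item[3)] Parameters:
\begin{itemize}
\item[$\mathcal R$:] the rectangle in which $(d,\tau)$ varies;
\item[$a_A,a_B$:] the coefficients of the errors $\chi_A,\chi_B$;
\item[$m_A,m_B$:] the means of $v$ over $\partial C_A$ and $\partial C_B$;
\item[$P_1,P_2$:] the balancing functions, see \eqref{P}.
\end{itemize}
\end{itemize}

\begin{thebibliography}{99}

\bibitem{A} A. D. Alexandrov, \emph{Uniqueness theorems for surfaces in the large V}, Vestnik Leningrad Univ. 13 (1958), 5--8.

\bibitem{ALM} L. J. Al\'ias, J. H. S. de Lira, J. M. Malacarne, \emph{Constant higher-order mean curvature hypersurfaces in Riemannian spaces}, J. Inst. Math. Jussieu 5 (2006), 527--562.

\bibitem{ALP} L. J. Al\'ias, R. L\'opez, B. Palmer, \emph{Stable constant mean curvature surfaces with circular boundary}, Proc. Amer. Math. Soc. 127 (1999), 1195--1200.

\bibitem{AM} L. J. Al\'ias, J. M. Malacarne, \emph{Constant scalar curvature hypersurfaces with spherical boundary in Euclidean space}, Rev. Mat. Iberoamericana 18 (2002), 431--442.

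\bibitem{BMRS} F. Brito, R. Sa Earp, W. Meeks, H. Rosenberg, \emph{Structure theorems for constant mean curvature surfaces bounded by a planar curve}, Indiana Univ. Math. J. 40 (1991), 333--343.

\bibitem{E} J. M. Espinar, \emph{The spherical cap conjecture for immersed disks}, arXiv:2609.24766.

\bibitem{HR} L. Hauswirth, R. Rodiac, \emph{Harmonic maps with prescribed degrees on the boundary of an annulus and bifurcation of catenoids}, arXiv:1503.03648.

\bibitem{Ka} N. Kapouleas, \emph{Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. 33 (1991), 683--715.

\bibitem{Ko} M. Koiso, \emph{Symmetry of hypersurfaces of constant mean curvature with symmetric boundary}, Math. Z. 191 (1986), 567--574.

\bibitem{MN} D. Maximo, I. Nunes, \emph{Constant mean curvature disks with circular boundary}, arXiv:2609.28929.

\bibitem{MP} R. Mazzeo, F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. 9 (2001), 169--237.

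\bibitem{NP} B. Nelli, G. Pipoli, \emph{Constant mean curvature hypersurfaces in $\hh^n\times\rr$ with small planar boundary}, arXiv:2110.03985.

\bibitem{NR} B. Nelli, H. Rosenberg, \emph{Some remarks on embedded hypersurfaces in hyperbolic space of constant curvature and spherical boundary}, Ann. Global Anal. Geom. 13 (1995), 23--30.

\bibitem{P} J. P\'erez, \emph{Stable embedded minimal surfaces bounded by a straight line}, Calc. Var. Partial Differential Equations 29 (2007), 267--279.

\bibitem{RR} A. Ros, H. Rosenberg, \emph{Constant mean curvature surfaces in a half-space of $\rr^3$ with boundary in the boundary of the half-space}, J. Differential Geom. 44 (1996), 807--817.

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem{W} B. White, \emph{Half of Enneper's surface minimizes area}, in: Geometric Analysis and the Calculus of Variations, International Press, 1996, 361--367.

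\end{thebibliography}

\end{document}
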